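\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\co}{\colon}
\renewcommand{\phi}{\varphi}
\newcommand\al{\alpha}
\newcommand\ka{\kappa}
\newcommand\ga{\gamma}
\newcommand\la{\lambda}
\newcommand\ep{\varepsilon}
\newcommand\pd{\partial}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\GL{\operatorname{GL}}
\newcommand\Lin{\operatorname{Lin}}
\newcommand\End{\operatorname{End}}
\newcommand\conv{\operatorname{conv}}
\newcommand\supp{\operatorname{supp}}
\newcommand\cR{\mathcal R}
\newcommand\cO{\mathcal O}
\newcommand\cN{\mathcal N}
\newcommand\cZ{\mathcal Z}
\newcommand\cG{\mathcal G}
\newcommand\fg{\mathfrak g}
\newcommand\fs{\mathfrak s}
\newcommand\fL{\mathfrak L}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
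\newtheorem*{claim}{Claim}
\newtheorem*{tprime}{Theorem \ref{t:main}$'$}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Thin sets of linearly equivalent sections]{Thin sets of linearly equivalent sections and a sharp ellipsoid characterization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B\subset\R^n$ be any convex body with 0 in the interior and let $2\le k<n$. Suppose that the sections of $B$ by a set of $k$-planes through 0 are linearly equivalent. We prove that if this set has Hausdorff dimension greater than $k(n-k)-1$, then either the sections are ellipsoids or $B$ is a cylinder near one of the planes. No smoothness, symmetry or strict convexity is assumed, and the bound is optimal for all $k$ and $n$. In particular this solves the local version of Banach's isometric subspace problem for all $k$, with open sets of planes replaced by sets of positive measure.
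\end{abstract}

\maketitle

\section{Introduction}

How many sections of a convex body have to be linearly equivalent before they are forced to be ellipsoids? The Grassmannian $\Gr_k(\R^n)$ has dimension $k(n-k)$, and we show that anything larger than a hypersurface is enough, apart from an obvious cylindrical exception.

\begin{theorem}\label{t:main}
Let $B\subset\R^n$ be a convex body with 0 in the interior and $2\le k<n$. Let $\mathcal E\subset\Gr_k(\R^n)$ be a set such that
$$
 \dim_H\mathcal E>k(n-k)-1
$$
and the sections $B\cap H$, $H\in\mathcal E$, are linearly equivalent.

Then either these sections are ellipsoids centered at 0, or there is $H\in\mathcal E$ in a neighborhood of which $B$ coincides with a cylinder with base $B\cap H$. In particular, if $\pd B$ contains no segments then the sections are ellipsoids.
\end{theorem}

Here $\dim_H$ is the Hausdorff dimension, and two sections are \textit{linearly equivalent} if a linear isomorphism of their planes takes one onto the other. A cylinder with base $B\cap H$ is the sum of $B\cap H$ and a subspace complementary to~$H$.

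For $\mathcal E=\Gr_k(\R^n)$ and symmetric $B$ this is Banach's isometric subspace problem \cite{Banach}. It was solved by Auerbach, Mazur and Ulam \cite{AMU} for $k=2$, by Gromov \cite{Gro} for even $k$ and for $n\ge k+2$, in \cite{BHJM} for $k\equiv1\pmod 4$, $k\ne133$, in \cite{IMN23} for $k=3$, and recently by Lu and Yang \cite{LY} for all odd~$k$. The first local result is due to Ivanov \cite{Iv}, who treated open sets $\mathcal E$, $k=2$, and smooth quadratically strictly convex bodies. Ivanov, Mamaev and Nordskova \cite{IMN25} extended it to arbitrary convex bodies and $k\in\{2,3\}$, again for open sets $\mathcal E$. In Theorem \ref{t:main} the dimension $k$ is arbitrary, and $\mathcal E$ may be totally disconnected and of measure zero. The latter is new already in the setting of \cite{Iv}.

\begin{example}
The bound in Theorem \ref{t:main} is optimal for all $k$ and $n$, even for real-analytic, symmetric, strictly convex bodies. Let $B$ be the unit ball of the norm $|y|+(|y|^2+y_n^2)^{1/2}$. Fix $c\in(0,1)$. The planes $H$ such that the orthogonal projection of the last basis vector to $H$ has length $c$ form a hypersurface in $\Gr_k(\R^n)$. On each of them the norm is isometric to the non-Euclidean norm $|x|+(|x|^2+c^2x_k^2)^{1/2}$.
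\end{example}

We prove a more precise statement, which is best expressed in terms of norms. Our norms need not be symmetric. A subspace $H$ of a normed space $(V,\Phi)$ is called \textit{cylindrical} if there is a linear projector $\pi\co V\to H$ such that $\Phi=\Phi\circ\pi$ in a neighborhood of $H\setminus\{0\}$. All subspaces close to a cylindrical one are cylindrical and isometric to it.

\begin{tprime}
Let $(V^n,\Phi)$ and $(X^k,\phi)$ be normed spaces, $2\le k<n$, and let $\phi$ be non-Euclidean. Then the subspaces of $V$ that are isometric to $X$ and not cylindrical form a compact set of Hausdorff dimension at most $k(n-k)-1$.
\end{tprime}

This clearly implies Theorem \ref{t:main}. The theorems of \cite{Iv,IMN25} also assert that ellipsoidal sections fit together into a quadric. The counterpart of this for thin sets holds with the same bound.

\begin{theorem}\label{t:euclid}
Let $(V^n,\Phi)$ be a normed space and $2\le k<n$. There is an at most countable set $\mathcal Q$ of nonnegative quadratic forms on $V$ with the following property. If $H\in\Gr_k(V)$ lies outside a certain set of Hausdorff dimension at most $k(n-k)-1$ and $\Phi|_H$ is Euclidean, then $\Phi^2|_H=Q|_H$ for some $Q\in\mathcal Q$. If the unit sphere of $\Phi$ contains no segments, then all forms in $\mathcal Q$ are positive definite.
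\end{theorem}

\begin{remark}
For $k\ge3$ the proof of Theorem \ref{t:main}$'$ uses the solution of the global problem in dimension $k+1$, so it is not a new proof of that result. The preprint \cite{LY} is needed only for those $k$ that are not covered by \cite{Gro,BHJM,IMN23}.
\end{remark}

Most of the work concerns hyperplanes. As in \cite{Iv,IMN23}, differentiating a family of isometries gives a first order equation, which we set up in Section \ref{sec:prelim}. In Section \ref{sec:analytic} we show that its analytic solutions are trivial, by continuing them as far as possible. In Section \ref{sec:thin} we show that a thin family of isometries is almost everywhere tangent to an analytic solution, and settle the hyperplane case for $k\ge3$. The case $k=2$ requires a different argument, given in Section \ref{sec:two}. In Section \ref{sec:codim} we pass to arbitrary codimension and prove Theorem \ref{t:euclid}.

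\section{Preliminaries}\label{sec:prelim}

Vector spaces carry auxiliary Euclidean norms $|\cdot|$. We write $d_xf$ for the differential of $f$ at $x$, and $v\otimes\la$ for the operator $x\mapsto\la(x)v$. A linear map $T$ is \textit{non-expanding} for a norm $\Phi$ if $\Phi\circ T\le\Phi$. A subspace is \textit{contracting} if it is the image of a non-expanding projector. This is a closed condition. We use the following known theorems.

\smallskip
(A) \textit{If all hyperplanes of a symmetric normed space of finite dimension at least~3 are isometric, then the space is Euclidean} \cite{Gro}, \cite[Theorem 1.1]{LY}.

(B) \textit{If all hyperplanes of a (possibly non-symmetric) normed space of finite dimension at least 3 are contracting, then the space is Euclidean.} This is the Blaschke--Kakutani theorem, see \cite[Theorem 1.2 and Remark 1.3]{IMN25}.

(C) \textit{A convex function $f$ is twice differentiable, i.e.\ has a second order Taylor expansion, at almost every point $y$. At such a point all subgradients of $f$ at $y+h$ equal $d_yf+d_y^2f(h,\cdot)+o(|h|)$.} This is Alexandrov's theorem, see \cite{Rock}.

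\begin{remark}\label{r:nonsym}
If the norm $\Psi$ in (A) is not assumed symmetric, its hyperplanes are still Euclidean. Indeed, (A) applies to $\Psi_1(y)=\Psi(y)+\Psi(-y)$ and $\Psi_2(y)=2\max\{\Psi(y),\Psi(-y)\}$. Hence $\{y:\Psi(y)=\Psi(-y)\}$ is the zero set of the nonnegative quadratic form $\Psi_2^2-\Psi_1^2$, so it is a subspace. It meets every 2-plane nontrivially and thus contains a hyperplane. On this hyperplane $\Psi=\Psi_1/2$ is Euclidean.
\end{remark}

\subsection*{Measures on sets of hyperplanes}
Until Section \ref{sec:codim} we assume that $V=X\oplus\R$ where $\dim X=k\ge2$. Put $\nu=(0,1)$. The hyperplanes not containing $\nu$ are the graphs
$$
 H_\al=\{(x,\al(x)):x\in X\},\qquad \al\in X^*.
$$
A finite compactly supported measure is \textit{$s$-Frostman} if the measure of every ball of radius $r$ is at most $Cr^s$. By Frostman's lemma \cite{Mat}, every Borel set of dimension greater than $s$ contains the support of such a nonzero measure. Its energies $I_t(\mu)=\iint|\al-\beta|^{-t}\,d\mu\, d\mu$ are finite for $t<s$.

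We call $\al$ a \textit{full point} of a set $F\subset X^*$ if every unit covector is a limit of $(\beta-\al)/|\beta-\al|$ along a sequence $\beta\to\al$ in $F$. If $\al\in F$ is not full, then $F$ misses a truncated open cone with vertex $\al$. Hence such points are covered by countably many Lipschitz hypersurfaces, and they form a null set for every $s$-Frostman measure with $s>k-1$.

Let $\sigma$ and $\sigma_\xi$ be the uniform probability measures on the Euclidean unit sphere $S\subset X$ and on $S\cap\ker\xi$. The next lemma is a variant of the projection theorems of Marstrand, Kaufman and Falconer (see \cite{Mat}) and of Orponen's estimate for radial projections \cite{Orp}.

\begin{lemma}\label{l:proj}
Let $\mu$ be an $s$-Frostman probability measure on the unit ball of $X^*$, where $s>1$.

(a) A null cone in $V$ meets $H_\al$ in a null subset of $H_\al$ for $\mu$-almost all $\al$.

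(b) There are $C,c>0$, depending only on $k$, $s$ and the Frostman constant, such that for every Borel set $A\subset X^*\times S$,
$$
 \iint\sigma_{\al-\beta}\{x:(\al,x)\in A\}\,d\mu(\al)\,d\mu(\beta)\le C\,(\mu\times\sigma)(A)^c .
$$
\end{lemma}

\begin{proof}
Let $\rho_x$ be the image of $\mu$ under $\al\mapsto\al(x)$, and let $0<2\ga<\min\{s-1,1\}$. In polar coordinates we get the Sobolev bound
$$
 \int_S\|\rho_x\|^2_{H^\ga}\,d\sigma=C\int|\hat\mu(\eta)|^2(1+|\eta|^2)^\ga|\eta|^{1-k}\,d\eta\le C(1+I_{1+2\ga}(\mu)).
$$
Thus almost all $\rho_x$ are absolutely continuous, and (a) follows by Fubini's theorem. Moreover $\int\|\rho_x\|_q^2\,d\sigma\le C$ for $q=2$ and for some $q>2$.

By regularity it suffices to prove (b) with a continuous function $0\le f\le1$ in place of the indicator of $A$. Let $\rho'_x\le\rho_x$ be the image of $f(\cdot,x)\mu$ and let $m(x)\le1$ be its mass. We have $\int f\,d\sigma_\xi\le C\lim_{\delta\to0}\delta^{-1}\int_{|\xi(x)|<\delta}f\,d\sigma$ for $0<|\xi|\le2$. By Fatou's lemma and the Cauchy--Schwarz inequality, the left-hand side in (b) is therefore at most $C\int\|\rho'_x\|_2\|\rho_x\|_2\,d\sigma$. Since $\|\rho'_x\|_2\le m(x)^\theta\|\rho_x\|_q^{1-\theta}$ for some $\theta\in(0,1)$, H\"older's inequality bounds this by $C(\int m^2d\sigma)^{\theta/2}\le C(\int m\,d\sigma)^{\theta/2}$.
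\end{proof}

\subsection*{Families of isometries}
Fix a non-Euclidean norm $\phi$ on $X$. Let $G$ be its group of linear isometries, $\fg$ the Lie algebra of this compact group, and $\fs$ a complement to $\fg$ in $\End X$. A locally Lipschitz function that is annihilated almost everywhere by a smooth vector field is invariant under its flow. In particular $A\in\fg$ if and only if $d_x\phi(Ax)=0$ for almost all~$x$.

\begin{lemma}\label{l:slice}
A small open ball $Y$ about the identity $I$ in $I+\fs$ has the following properties.

(a) If $P\in Y$, $A\in\fs$ and $d_{Px}\phi(Ax)=0$ for almost all $x$, then $A=0$.

(b) $|P_1-P_2|\le C\max_S|\phi\circ P_1-\phi\circ P_2|$ for all $P_1,P_2\in Y$.

(c) Multiplication is an analytic diffeomorphism from $G\times Y$ onto a neighborhood of $G$. Every norm that is isometric and sufficiently close to $\phi$ equals $\phi\circ P$ with $P\in Y$.
\end{lemma}

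\begin{proof}
In (a) we have $A\in\fg P\cap\fs$, which is zero for $P$ near $I$. For a smooth compactly supported $g$, the integral $\int\phi(Px)g(x)\,dx$ is smooth in $P$, by a change of variables. By (a), finitely many such integrals give an immersion of $I+\fs$ near $I$. This proves (b). The multiplication is a local diffeomorphism, and it is injective by (b). Finally, if $\phi\circ P_j\to\phi$ then the $P_j$ are bounded and accumulate only in~$G$.
\end{proof}

We say that $x_1,\dots,x_m\in X$, $m=\dim\fs$, are \textit{determining} for $P\in Y$ if the map $A\mapsto(d_{Px_i}\phi(Ax_i))_{i}$ is an isomorphism $\fs\to\R^m$. By (a) such points can be chosen in any set of full measure.

Let $P\in\GL(X)$ and let $P'\co\la\mapsto P'_\la$ be a linear map from $X^*$ to $\End X$. We call the pair $(P,P')$ \textit{admissible} if there is a function $\psi$ such that
\be\label{e:adm}
 d_{Px}\phi(P'_\la x)=\la(x)\psi(x)\qquad\text{for all $\la\in X^*$ and almost all $x$}.
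\ee
It is \textit{trivial} if one can take $\psi(x)=d_{Px}\phi(v)$ for some $v\in X$. Let $\cR$ be the linear space of all $R$ such that $(I,R)$ is admissible. Define $R(P,P')$ by $R_\la=P'_{\la\circ P}P^{-1}$. Then $(P,P')$ is admissible if and only if $R(P,P')\in\cR$. Thus, however rough $\phi$ is, admissibility is an algebraic condition of the form
\be\label{e:pde}
 \Lambda(P)P'=0,
\ee
where $\Lambda(P)$ is a linear map depending rationally on $P\in\GL(X)$.

A \textit{solution} is a real-analytic map $P$ from an open set $\cO\subset X^*$ to $\GL(X)$ such that all pairs $(P(\al),d_\al P)$ are admissible. Equivalently, the function $\phi(P(\al)x)$ of $(\al,x)$ is annihilated by the vector fields $\la(x)\pd_\ka-\ka(x)\pd_\la$, where $\pd_\la$ is the derivative in $\al$ along $\la$. For convex $\cO$ this means that $\phi(P(\al)x)$ depends only on the point $(x,\al(x))\in V$.

\section{Analytic families of isometric sections}\label{sec:analytic}

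\begin{prop}\label{p:analytic}
If $k\ge3$ and $P$ is a solution, then all pairs $(P(\al),d_\al P)$ are trivial.
\end{prop}

The proof is by analytic continuation. It rests on the fact that \eqref{e:pde} is a system of finite type.

\begin{lemma}\label{l:small}
For every $L>1$ there is $\ep>0$ with the following property. Every $Y$-valued solution on a ball satisfying $|P-I|\le\ep$ extends to a solution on the concentric ball of $L$ times the radius.
\end{lemma}

\begin{proof}
The equation is invariant under translations and dilations of $\al$, so we consider the unit ball. Let $N=k^2$ and $P\in Y$. Suppose that $T$ is a symmetric $(N+1)$-linear map from $X^*$ to $\fs$ such that all pairs $(P,T(\cdot,\la_1,\dots,\la_N))$ are admissible. By symmetry,
$$
 d_{Px}\phi(T(\la_0,\dots,\la_N)x)=\chi(x)\la_0(x)\cdots\la_N(x)
$$
almost everywhere, for some function $\chi$. If $\chi\ne0$ on a set of positive measure, the right-hand sides span a space of dimension at least $N+2>\dim\fs$, which is impossible. So $T=0$ by Lemma \ref{l:slice}(a).

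Consequently, after differentiating \eqref{e:pde} $N$ times we can solve for the top derivative. Every $Y$-valued solution satisfies
\be\label{e:finite}
 d^{N+1}P=\mathcal F(P,dP,\dots,d^NP),
\ee
where $\mathcal F$ is a sum of terms multilinear in $d^{j_1}P,\dots,d^{j_l}P$, $j_1+\dots+j_l=N+1$, with coefficients analytic in $P$. Put $h=\max_{1\le j\le N}|d^jP|^{1/j}$. Then $|d^{N+1}P|\le Ch^{N+1}$ as long as $P$ is close to~$I$.

We claim that $h(0)\to0$ as $\ep\to0$. Otherwise there is a sequence of solutions converging uniformly to $I$ with $h(0)\ge c>0$. For each of them let $\al_*$ maximize $(\frac12-|\al|)h(\al)$. Then $h\le2h(\al_*)$ within distance $c/(4h(\al_*))$ of $\al_*$. The maps $\beta\mapsto P(\al_*+\beta/h(\al_*))$, $|\beta|\le c/4$, are thus bounded in $C^{N+1}$, so they converge to $I$ in $C^N$. But each has a derivative of order between 1 and $N$ whose norm at 0 is~1. This proves the claim.

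By \eqref{e:finite}, the $N$-jet of $P$ at $t\al$ satisfies an analytic ordinary differential equation in $t$ with parameter $\al$, and the jet of the constant $I$ is an equilibrium. For small $\ep$ the trajectory exists for all $t\in[0,1]$ and $|\al|\le L$. This extends $P$ analytically, and \eqref{e:pde} persists by analyticity.
\end{proof}

Let $\Sph$ be the sphere of rays in $V^*$. We identify its subsets with cones and put $H_a=\ker a$ for $a\in\Sph$. A \textit{family} over an open set $U\subset\Sph$ is a collection of norms $\Psi_a$ on $H_a$, $a\in U$, with two properties that hold locally in $U$: the norms agree on the intersections of their hyperplanes, and they are pull-backs of $\phi$ by isomorphisms $H_a\to X$ analytic in~$a$. Every splitting $V\cong X\oplus\R$ identifies an open hemisphere with $X^*$. In such a chart families are locally given by
$$
 u_\al(x):=\Psi_\al(x,\al(x))=\phi(P(\al)x),
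$$
where $P$ is a solution. Families are analytic sections of a bundle with fiber $G\backslash\GL(X)$, so their continuation along a path is unique. For $y\in V$, the value $\Psi_a(y)$ is constant on each connected component of $\{a\in U:a(y)=0\}$.

\begin{lemma}\label{l:boundary}
Consider a family over a convex open set $\cO\subset X^*$, and let $\al_*\in\pd\cO$. If $u_\al$ converges to a norm as $\al\to\al_*$, then the family extends to the union of $\cO$ and a ball about~$\al_*$.
\end{lemma}

\begin{proof}
The limit is isometric to $\phi$, and after a linear change of $x$ it equals $\phi$. By Lemma \ref{l:slice}, on $\cO\cap B_\delta(\al_*)$ the family is given by a $Y$-valued solution, which is uniformly close to $I$ for small $\delta$. This convex set contains a ball of radius $c\delta$ with $c$ independent of $\delta$. Apply Lemma \ref{l:small} to this ball with $L=2/c$.
\end{proof}

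It suffices to prove Proposition \ref{p:analytic} at $\al=0$. The solution defines a family near the corresponding point $a_0\in\Sph$. Let $U$ be the set of all $a\ne-a_0$ such that this family can be continued along the shortest arc from $a_0$ to $a$. Then $U$ is open, and the continuations form a family over $U$. The following lemma is similar in spirit to Bochner's tube theorem.

\begin{lemma}\label{l:hull}
If $A\subset U$ is compact and lies in an open hemisphere containing $a_0$, then the convex hull of $A$ lies in~$U$.
\end{lemma}

\begin{proof}
Use this hemisphere as a chart, with $a_0$ at 0. Enlarging $A$, assume that it is star-shaped about 0 and contains a neighborhood of 0. Let $\cO_t$ be the interior of $t\conv A$, and take the largest $t\le1$ such that $\cO_t\subset U$.

For $\al\in tA$ put $\Psi(x,\al(x))=u_\al(x)$. This is well defined. Indeed, if $\al,\beta\in tA$ and $\al(x)=\beta(x)$, then $u_{\theta\al}(x)=u_{\theta\beta}(x)$ for $0<\theta<1$ by the convexity of $\cO_t$, and we let $\theta\to1$. By compactness $\Psi$ is continuous on $\bigcup_{\al\in tA}H_\al$, and it is positive outside~0.

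Since $A$ is connected, each linear function $\al\mapsto\al(x)$ has the same range on $A$ and on $\conv A$. Hence the domain of $\Psi$ contains $H_\ga$ for all $\ga\in\overline{\cO_t}$. Moreover, for $\ga\in\cO_t$ and $x\in X$ there is $\al\in tA\cap\cO_t$ with $\al(x)=\ga(x)$, so $u_\ga(x)=\Psi(x,\ga(x))$. Thus Lemma \ref{l:boundary} applies at every point of $\pd\cO_t$, and $\overline{\cO_t}\subset U$. As $U$ is open, $t=1$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{p:analytic}]
By Lemma \ref{l:hull}, the cone $U$ contains $a+b$ whenever $a,b\in U$ and $a_0,a,b$ are linearly independent. So $\overline U$ is a convex cone.

Suppose that $\overline U=V^*$. Since $U$ is open and dense, every covector not proportional to $a_0$ is such a sum. Hence $U=\Sph\setminus\{-a_0\}$. All sets $\{a\in U:a(y)=0\}$ are then connected, so the norms $\Psi_a$ are restrictions of one function on $V$. It is a norm, because any two vectors lie in a hyperplane. By Remark \ref{r:nonsym}, $\phi$ is Euclidean, a contradiction.

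Therefore $U$ lies in an open hemisphere, and it is convex by Lemma \ref{l:hull}. The norms $\Psi_a$ are restrictions of a continuous positive function $\Psi$ on the open set $W=\bigcup_{a\in U}H_a\setminus\{0\}$.

Let $a\in\pd U$ be a smooth point, that is, a point where $U$ has a unique supporting hyperplane. Let $y_a\in H_a$ be the vector defining this hyperplane, normalized by $a_0(y_a)=1$. Then $H_a\setminus\R y_a\subset W$. Take a chart centered at $a$. As $\al\to0$ in $U$, the norms $u_\al$ converge to $\Psi$ on $H_a\setminus\R y_a$. Being convex, they converge locally uniformly, and the limit is $\phi\circ P_*$ for a linear map $P_*$ with $\ker P_*\subset\R y_a$. Since $a\notin U$, Lemma \ref{l:boundary} shows that $P_*$ is not invertible. Hence
\be\label{e:null}
 \Psi(y+ty_a)=\Psi(y)\qquad\text{for all $y\in H_a\setminus\R y_a$ and $t\in\R$}.
\ee

If $U$ is a hemisphere, then $y_a$ is the same vector $(-w,1)$ for all $a\in\pd U$ (we return to the original chart), and the hyperplanes $H_a$, $a\in\pd U$, cover $V$. By \eqref{e:null},
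$$
 \phi(P(\al)x)=\phi\big(P(0)(x+\al(x)w)\big)
$$
for small $\al$. Differentiating at 0 we see that $(P(0),d_0P)$ is trivial.

It remains to exclude the case when $U$ is not a hemisphere. For a hyperplane $E\subset H_{a_0}$, the great circle $\{a:a|_E=0\}$ meets $U$ in an arc with endpoints $a_\pm$. For almost all $E$ both endpoints are smooth, because the non-smooth points are null in $\pd U$ and $a\mapsto H_a\cap H_{a_0}$ is Lipschitz on $\pd U$. For almost all $E$ they are not antipodal, because the largest subspace in $\overline U$ has dimension at most $k-1$. Finally, for almost all $E$ the function $\Psi$ is differentiable at almost every point of $E$. Indeed, near a point of $H_{a_0}\setminus\{0\}$ we have $\Psi(x,z)=\phi(P(z\la/\la(x))x)$ for a suitable $\la$, so $\Psi$ is differentiable at $(x,0)$ whenever $\phi$ is differentiable at $P(0)x$.

For such $E$ put $v=y_{a_+}-y_{a_-}\in H_{a_0}$. Then $v\notin E$, since otherwise $y_{a_+}$ would belong to $H_{a_+}\cap H_{a_-}=E\subset H_{a_0}$. By \eqref{e:null}, $d_e\Psi(v)=0$ for almost all $e\in E$. By convexity the projector of $H_{a_0}$ onto $E$ along $v$ is non-expanding. So almost all hyperplanes of $(X,\phi)$ are contracting, hence all of them are. By (B), $\phi$ is Euclidean, a contradiction.
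\end{proof}

\section{Thin sets of hyperplanes}\label{sec:thin}

In this section and the next we prove the hyperplane case of Theorem \ref{t:main}$'$.

\begin{prop}\label{p:hyper}
Theorem \ref{t:main}$'$ holds for $n=k+1$.
\end{prop}

The set in Theorem \ref{t:main}$'$ is compact, since being isometric to $X$ is a closed condition and being cylindrical is an open one. Suppose that Proposition \ref{p:hyper} fails. Then this set contains the support $F$ of an $s$-Frostman probability measure $\mu$ with $s>k-1$. Choose coordinates such that $0\in F$ and $\Phi(x,0)=\phi(x)$, and restrict $\mu$ to a small neighborhood of 0. By Lemma \ref{l:slice},
\be\label{e:iso}
 \Phi(x,\al(x))=\phi(P_\al x),\qquad\al\in F,
\ee
where $\al\mapsto P_\al\in Y$ is Lipschitz. Call $\al\in F$ \textit{good} if it is a full point of $F$ and $\Phi$ is twice differentiable at almost every point of $H_\al$. By (C) and Lemma \ref{l:proj}(a), $\mu$-almost all points are good.

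\begin{lemma}\label{l:jet}
For every good $\al$ there is an analytic $Y$-valued map $\tilde P$ defined near $\al$ such that $P_\beta=\tilde P(\beta)+o(|\beta-\al|^2)$ for $\beta\in F$. Its differential $P'_\al=d_\al\tilde P$ satisfies
\be\label{e:first}
 d_{P_\al x}\phi(P'_{\al,\la}x)=\la(x)\,d_{(x,\al(x))}\Phi(\nu)
\ee
for almost all $x$, so the pair $(P_\al,P'_\al)$ is admissible. Furthermore $P'_\beta=d_\beta\tilde P+o(|\beta-\al|)$ for good~$\beta$.
\end{lemma}

\begin{proof}
Choose determining points $x_i$ for $P_\al$ such that $\Phi$ is twice differentiable at $(x_i,\al(x_i))$. Let $\Phi_i$ and $\phi_i$ be the second order Taylor polynomials of $\Phi$ at this point and of $\phi$ at $P_\al x_i$. By the inverse function theorem, the equations
\be\label{e:taylor}
 \phi_i(\tilde P(\beta)x_i)=\Phi_i(x_i,\beta(x_i))
\ee
define $\tilde P$ with $\tilde P(\al)=P_\al$. By \eqref{e:iso}, $P_\beta$ satisfies them up to $o(|\beta-\al|^2)$, which gives the first claim. Since $\al$ is a full point, we can differentiate \eqref{e:iso} along $F$ in every direction and obtain \eqref{e:first}.

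Now write \eqref{e:first} at a good point $\beta$ and let $x\to x_i$. Along a subsequence we get $p_i(P'_{\beta,\la}x_i)=\la(x_i)q_i(\nu)$, where $p_i$ and $q_i$ are subgradients of $\phi$ at $P_\beta x_i$ and of $\Phi$ at $(x_i,\beta(x_i))$. By (C), this linear system for $P'_\beta$ differs by $o(|\beta-\al|)$ from the nondegenerate system for $d_\beta\tilde P$ obtained by differentiating \eqref{e:taylor}.
\end{proof}

The next lemma is the main step. Since $\Phi$ has only two derivatives, the integrability conditions of \eqref{e:pde} cannot be obtained by further differentiation. We show instead that either $\phi$ is analytic almost everywhere or these conditions hold automatically.

\begin{lemma}\label{l:trivial}
If $k\ge3$, then $(P_\al,P'_\al)$ is trivial for $\mu$-almost all $\al$.
\end{lemma}

\begin{proof}
Let $\fL$ be the Lie algebra of polynomial vector fields on $X$ generated by the fields
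$$
 \la(x)R_\ka x-\ka(x)R_\la x,\qquad R\in\cR,\quad\la,\ka\in X^*.
$$
The generators annihilate $\phi$ as a distribution, hence so does all of $\fL$. Let $\Omega\subset X\setminus\{0\}$ be the Zariski open set where the space of values $\fL(x)\subset X$ has maximal dimension, and let $r$ be the dimension of its annihilator $\fL(x)^\perp$ there. Since $d_x\phi\in\fL(x)^\perp$ almost everywhere, $r\ge1$.

\smallskip
\textit{Case 1: $r=1$.}
Then $d_x\phi$ is almost everywhere proportional to a nonzero polynomial covector field $\omega_x$. By Euler's identity $d_x\log\phi=\omega_x/\omega_x(x)$ almost everywhere. So $\phi$ is analytic outside the proper algebraic set $\Delta=\{\omega_x(x)=0\}$.

The set $\Delta$ contains only finitely many hyperplanes, and $\mu$ vanishes on lines. Hence $P_\beta(\ker(\al-\beta))\not\subset\Delta$ for almost all pairs $(\al,\beta)$. Fix a good $\al$ such that this holds for almost all $\beta$, and so for a dense set of $\beta\in F$. Consider the points $x$ such that $x\in\ker(\al-\beta)$ and $P_\al x,P_\beta x\notin\Delta$ for some $\beta\in F\setminus\{\al\}$. They are dense in $X$, because $\al$ is a full point. As $d\phi$ is continuous outside $\Delta$, we can choose among them determining points $x_i$ for $P_\al$. Let $\beta_i$ be the corresponding points of $F$, and choose analytic functions $x_i(\ga)\in\ker(\ga-\beta_i)$ with $x_i(\al)=x_i$. By \eqref{e:iso},
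$$
 \phi(P_\ga x_i(\ga))=\phi(P_{\beta_i}x_i(\ga))
$$
for $\ga\in F$ near $\al$. By the implicit function theorem $P_\ga=P(\ga)$ for these $\ga$, where $P$ is an analytic map on a ball about $\al$. It satisfies \eqref{e:pde} at all good points near $\al$. These have positive measure, so they do not lie in a proper analytic subset. Hence $P$ is a solution, and Proposition \ref{p:analytic} applies.

\smallskip
\textit{Case 2: $r\ge2$.}
Let $\cN=\{(x,p):x\in\Omega,\ p\in\fL(x)^\perp\}$. This is a manifold of dimension $k+r$. Choose a nonempty open set $\cN_0\subset\cN$ on which $(x,p)\mapsto p$ is a submersion with connected fibers onto a connected analytic submanifold $\Pi\subset X^*$. The fibers have dimension at least $r\ge2$.

For $(x,p)\in\cN$ and $R\in\cR$, the definition of $\fL$ gives a number $\psi_R$ such that
$$
 p(R_\la x)=\psi_R\,\la(x)\qquad\text{for all $\la$}.
$$
This number is an eigenvalue of the operator $M$ defined by $\la(My)=p(R_\la y)$, and $M$ does not depend on $x$. Hence $\psi_R$ is constant on the fibers of $\cN_0$. We regard it as an analytic function on $\Pi$, linear in $R$. If it vanishes on an open subset of $\Pi$, then $R_\la x\in\fL(x)$ on an open set and hence on all of $\Omega$. Therefore
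\be\label{e:inj}
 \psi_R=0\text{ on a nonempty open set}\ \Longrightarrow\ R_\la\in\fg\text{ for all }\la .
\ee
Extend $R\mapsto\psi_R$ linearly to $\Lin(X^*,\End X)$. To a jet $J=(\al,P,P')$ we assign the set
$$
 \Sigma_J=\{(p\circ P-\psi_R(p)\al,\ \psi_R(p)):p\in\Pi\}\subset X^*\oplus\R=V^*,\qquad R=R(P,P').
$$
Restricting such a covector to $H_\al$ recovers $p\circ P$. So $\Sigma_J$ is a submanifold, and the vector $(-\al,1)$ is nowhere tangent to it.

\begin{claim}
Let $J(\beta)=(\beta,P(\beta),d_\beta P)$, where $P$ is analytic and satisfies \eqref{e:pde} up to $O(|\beta-\al|^2)$. Then at $\beta=\al$ the velocities of all points of $\Sigma_{J(\beta)}$ are tangent to $\Sigma_{J(\al)}$.
\end{claim}

Fix $p\in\Pi$, and take $x_0$ such that $(P(\al)x_0,p)\in\cN_0$. By the Frobenius theorem, $\fL$ has a local analytic first integral $u$ whose differential at $P(\al)x_0$ is $p$. Put $f(\beta,x)=u(P(\beta)x)$, and let $\psi(\beta,x)$ be the value of $\psi_{R(P(\beta),d_\beta P)}$ at $d_{P(\beta)x}u\in\Pi$. Then
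$$
 \pd_\la f=\la(x)\psi+O(|\beta-\al|^2),
$$
and the covector $q(\beta)=(d_xf-\psi\beta,\psi)|_{x=x_0}$ belongs to $\Sigma_{J(\beta)}$. Let $\la(x_0)=0$. At $(\al,x_0)$ the symmetry of second derivatives gives $\ka(x_0)\pd_\la\psi=\la(x_0)\pd_\ka\psi=0$ for all $\ka$, and $\pd_\la d_xf=\psi\la$. Hence $\pd_\la q=0$. This shows that the velocity in the direction $\la$ of the point with parameter $p$ is tangent to $\Sigma_{J(\al)}$. That velocity is linear in $\la$ and does not depend on $x_0$. The fiber over $p$ provides two linearly independent choices of $x_0$, and their annihilators span $X^*$. The claim follows.

\smallskip
Now suppose that the set $F_1$ of good points with nontrivial pairs has positive measure, and put $J_\al=(\al,P_\al,P'_\al)$. Choose a minimal real algebraic set
$$
 \cZ\subset X^*\times(I+\fs)\times\Lin(X^*,\fs)
$$
such that $F_2=\{\al\in F_1:J_\al\in\cZ\}$ has positive measure. By minimality $\cZ$ is irreducible, \eqref{e:pde} holds on $\cZ$, and every proper algebraic subset of $\cZ$ is avoided by $J_\al$ for almost all $\al\in F_2$.

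Call a $k$-plane at $J=(\al,P,P')$ \textit{holonomic} if it consists of the vectors $(\la,P'_\la,T(\la,\cdot))$, $\la\in X^*$, for a symmetric bilinear map $T$. At a nonsingular point $J\in\cZ$, tangency of this plane to $\cZ$ is an inhomogeneous linear system for $T$ with coefficients polynomial in $J$. Pick a full point $\al$ of $F_2$ such that $J_\al$ is nonsingular and both the matrix and the augmented matrix of this system have at $J_\al$ their maximal ranks on $\cZ$. By Lemma \ref{l:jet} the system is solvable at $J_\al$, with $T=d^2_\al\tilde P$. So it is solvable at all nearby points of~$\cZ$.

For $J$ near $J_\al$, write a small piece of $\Sigma_J$ as the graph of an analytic map $\zeta\mapsto g(J,\zeta)$ in fixed linear coordinates. By the claim, every holonomic plane tangent to $\cZ$ annihilates all functions $g(\cdot,\zeta)$. On the other hand, let a tangent vector of $\cZ$ of the form $(0,0,\dot P')$ annihilate these functions. It moves the points of $\Sigma_J$ with velocities $\psi_{\dot R}(p)(-\al,1)$, where $\dot R=R(P,\dot P')\in\cR$. Hence $\psi_{\dot R}$ vanishes on an open set, and $\dot P'=0$ by \eqref{e:inj} and Lemma \ref{l:slice}(a).

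It follows that the holonomic tangent plane is unique at each point near $J_\al$, so these planes form an analytic distribution on $\cZ$. Let $\xi_\la$ be its section projecting to the constant vector $\la$. Since $T$ is symmetric, the bracket $[\xi_\la,\xi_\ka]$ has the form $(0,0,\dot P')$. It annihilates all $g(\cdot,\zeta)$, so it is zero. The integral manifold through $J_\al$ is the 1-jet of a solution. By Proposition \ref{p:analytic} the pair $(P_\al,P'_\al)$ is trivial, contrary to $\al\in F_1$.
\end{proof}

A line $\tau\subset V$ is an \textit{axis} of a hyperplane $H$ if it is the kernel of a non-expanding projector onto $H$. If $\al$ is good and $(P_\al,P'_\al)$ is trivial, then by \eqref{e:first} some vector in $\nu+H_\al$ is annihilated by $d_y\Phi$ for almost all $y\in H_\al$. By convexity this vector spans an axis of~$H_\al$.

\begin{lemma}\label{l:axes}
(a) Let $\al\in F'\subset X^*$, and let the hyperplanes $H_\beta$, $\beta\in F'$, have a common axis. Suppose that the limit directions of $F'$ at $\al$ contain a nonempty open set symmetric about 0. Then $H_\al$ is cylindrical.

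(b) If distinct hyperplanes $H,H'$ have distinct axes $\tau,\tau'$, then there is a non-expanding projector of $H$ onto $H\cap H'$ with kernel $(\tau+\tau')\cap H$.
\end{lemma}

\begin{proof}
(a) Change coordinates so that $\al=0$ and the axis is $\R\nu$. Then $\Phi(x,z)\ge\Phi(x,0)$, with equality if $z=\beta(x)$ for some $\beta\in F'$. By convexity equality holds for all $\beta\in\conv F'$, and this set is a neighborhood of~0.

(b) Let $\pi,\pi'$ be the two projectors. The non-expanding map $\pi\pi'|_H$ equals $I-v\otimes\xi$, where $\ker\xi=H\cap H'$ and $v$ spans $\pi(\tau')$. Its powers are bounded, so $\xi(v)\ne0$, and their Ces\`aro means converge to the required projector.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{p:hyper} for $k\ge3$]
By Lemma \ref{l:trivial} almost every $H_\al$ has an axis. By closedness this holds for all $\al\in F$. By (B), the covectors $\xi$ whose kernels are not contracting for $\phi\circ P_\al$ form a nonempty open symmetric cone $\Gamma_\al$. Let $\al$ be a full point of $F$ and $\tau$ an axis of $H_\al$. By Lemma \ref{l:axes}(b), $\tau$ is an axis of $H_\beta$ for all $\beta\in F\cap(\al+\Gamma_\al)$. By Lemma \ref{l:axes}(a), $H_\al$ is cylindrical. This contradicts the choice of~$F$.
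\end{proof}

\section{Planes in a three-dimensional space}\label{sec:two}

We keep the notation of Section \ref{sec:thin} and let $k=2$. Now axes are easy to find, but (B) is not available to show that they coincide. Note that $\fg=0$, since $\phi$ is not Euclidean.

\begin{lemma}\label{l:two}
For every good $\al$ the plane $H_\al$ has a unique axis $\tau_\al$. It lies in the kernels of both $d_y\Phi$ and $d^2_y\Phi$ for almost all $y\in H_\al$.
\end{lemma}

\begin{proof}
We first describe $\cR$, using an argument from \cite[Section 3]{Iv}. Let $R\in\cR$. The quadratic vector field $w(x)=R_{\det(x,\cdot)}x$ preserves $\phi$. The cubic form $\det(x,w(x))$ vanishes on a line. This line is invariant under the flow, so $w$ vanishes on it. Hence $w$ is a linear function times a linear vector field, and the latter belongs to $\fg=0$. Thus $R_\la x=0$ whenever $\la(x)=0$, which means that $R_\la=v\otimes\la$ for some $v\in X$.

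So all admissible pairs are trivial, and $H_\al$ has an axis. Every axis lies in $\ker d_y\Phi$ for almost all $y\in H_\al$. No nonzero vector of $H_\al$ has this property, so the axis is unique.

Change coordinates so that $\al=0$, $P_0=I$ and $\tau_0=\R\nu$, and apply Lemma \ref{l:jet}. By \eqref{e:first}, $d_0\tilde P=0$. Expanding \eqref{e:iso} to second order gives
$$
 d_x\phi(T(\ka,\la)x)=\ka(x)\la(x)\,d^2_{(x,0)}\Phi(\nu,\nu)
$$
almost everywhere, where $T=d_0^2\tilde P$. Therefore $T(\ka,\cdot)\in\cR$, and $T(\ka,\la)=v_\ka\otimes\la=v_\la\otimes\ka$. This forces $T=0$. Since $d^2\Phi$ is nonnegative, $\nu$ lies in its kernel.
\end{proof}

By uniqueness, $\tau_\al$ is continuous on the set of good points. Let $\cG\subset S$ be the set of all $x$ such that $\phi$ is twice differentiable at $x$, $d_x^2\phi=0$, and the ray through $x$ meets no nondegenerate closed segment contained in the curve $\{\phi=1\}$.

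\begin{lemma}\label{l:pairs}
For almost all pairs $(\al,\beta)$ we have $\tau_\al\ne\tau_\beta$, and both unit vectors of the line $P_\al(\ker(\al-\beta))$ belong to~$\cG$.
\end{lemma}

\begin{proof}
A set of positive measure with a common axis would have a full point, contrary to Lemma \ref{l:axes}(a). This gives the first claim.

Next, $F'=\{\beta:\tau_\beta\subset\Pi\}$ is null for every plane $\Pi\subset V$. Otherwise take $\al\in F'$ which is a full point of $\supp(\mu|_{F'})$. For almost all $\beta\in F'$, Lemma \ref{l:axes}(b) bounds the angle between $H_\al\cap H_\beta$ and $H_\al\cap\Pi$ from below by a positive constant. This contradicts fullness.

By Lemma \ref{l:proj}(b), for almost all pairs the last assertion of Lemma \ref{l:two} holds for both $\al$ and $\beta$ at every nonzero $y\in H_\al\cap H_\beta$. Then $\ker d_y\Phi=\tau_\al+\tau_\beta$. The kernel of $d^2_y\Phi$ contains this plane and $y$, so $d_y^2\Phi=0$. The tangent direction of the unit circle of $H_\al$ at $y/\Phi(y)$ is $(\tau_\al+\tau_\beta)\cap H_\al$. Segments in this circle have only countably many directions. By the previous paragraph they are all avoided for almost every~$\beta$.
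\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{p:hyper} for $k=2$]
We find small nondegenerate triangles in $F$ and pass to a limit.

Given $r_0>0$, choose a ball of radius $r\le r_0$ for which $\mu(B_r)/r^s$ is at least half the supremum over all such balls. Restrict $\mu$ to this ball, normalize, and rescale to the unit ball. The result is $s$-Frostman with constant 2, so Lemma \ref{l:proj}(b) applies with constants independent of $r_0$. Let $\al_1,\al_2,\al_3$ be independent random points for the restricted measure. Fix a compact set $\cG_0\subset\cG$ with $\sigma(\cG\setminus\cG_0)$ small, and a small $\delta>0$. By Lemmas \ref{l:proj}(b) and \ref{l:pairs}, the following holds with positive probability, for every $r_0$. The three axes are distinct, the lines $\ker(\al_i-\al_j)$ make angles at least $\delta$ with each other, and the unit vectors of the lines $P_{\al_i}(\ker(\al_i-\al_j))$ belong to $\cG_0$. Take a sequence of such triples with diameters tending to~0.

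For each triple change coordinates: identify $H_{\al_1}$ with $(X,\phi)$ by means of $P_{\al_1}$, and let $\nu$ be a unit vector of $\tau_{\al_1}$. These changes and their inverses are uniformly bounded. The three planes become graphs of covectors $a_i\to0$, and their axes are spanned by $(-b_i,1)$ with $b_i\in X$ bounded. The projector onto the $i$th plane, followed by the isometry to $X$ given by $P_{\al_i}$, has the form $(x,z)\mapsto L_i(x+zb_i)$ with $L_i\to I$. Here $a_1=0$, $b_1=0$ and $L_1=I$. For all $i$, $j$ and $x$,
\be\label{e:ineq}
 \phi\big(L_i(x+a_j(x)b_i)\big)\le\Phi(x,a_j(x))=\phi\big(L_j(x+a_j(x)b_j)\big).
\ee
Let $r=\max|a_i|$ and $\rho=\max|b_i|>0$. The cases $j=1$ and $i=1$ of \eqref{e:ineq}, together with Lemma \ref{l:slice}(b), give $|L_i-I|\le Cr\rho$. Passing to a subsequence, assume that
$$
 a_i/r\to\bar a_i,\qquad b_i/\rho\to\bar b_i,\qquad (L_i-I)/(r\rho)\to M_i .
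$$
The $\bar b_i$ are not all equal. The $\bar a_i$ form a nondegenerate triangle, and the kernel of each $\xi_{ij}=\bar a_j-\bar a_i$, $i\ne j$, contains a vector $x_{ij}\in\cG_0$. Put $C_{ij}=M_j-M_i+(\bar b_j-\bar b_i)\otimes\bar a_j$. By \eqref{e:ineq}, at all points of differentiability of $\phi$,
\be\label{e:limit}
 d_x\phi(C_{ij}x)\ge0,\qquad\text{and}\qquad C_{ij}+C_{ji}=(\bar b_j-\bar b_i)\otimes\xi_{ij}.
\ee

Fix $i\ne j$. Let $p$ be the differential of $\phi$ at $x_{ij}$, and let $w$ span $\ker p$. By \eqref{e:limit}, the nonnegative functions $d_x\phi(C_{ij}x)$ and $d_x\phi(C_{ji}x)$ vanish at $x_{ij}$. Since $d_x\phi=p+o(|x-x_{ij}|)$, it follows that $p\circ C_{ij}=p\circ C_{ji}=0$. So $C_{ij}=w\otimes\eta$ and $C_{ji}=w\otimes\eta'$ with $\eta(x_{ij})=-\eta'(x_{ij})$. If this number were nonzero, \eqref{e:limit} would give $d_x\phi(w)=0$ almost everywhere near $x_{ij}$, contrary to $x_{ij}\in\cG$. Thus $\eta$ and $\eta'$ are multiples of $\xi_{ij}$, and by \eqref{e:limit} the coefficients do not have opposite signs. Hence $C_{ij}=\theta(\bar b_j-\bar b_i)\otimes\xi_{ij}$ with $\theta\in[0,1]$. In other words,
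$$
 (M_j+\bar b_j\otimes\bar a_j)-(M_i+\bar b_i\otimes\bar a_i)=b_{ij}\otimes\xi_{ij}
$$
for a point $b_{ij}$ of the segment $[\bar b_i,\bar b_j]$.

Summing over the sides of the triangle gives $b_{12}\otimes\xi_{12}+b_{23}\otimes\xi_{23}+b_{31}\otimes\xi_{31}=0$, so $b_{12}=b_{23}=b_{31}$. The three segments have a common point, hence the $\bar b_i$ are collinear. At least two of their differences are therefore nonzero multiples of one vector $v$. By \eqref{e:limit}, $\xi(x)\,d_x\phi(v)\ge0$ and $\xi'(x)\,d_x\phi(v)\ge0$, where $\xi,\xi'$ are, up to sign, the two corresponding covectors $\xi_{ij}$. So $d_x\phi(v)=0$ almost everywhere on the two sectors $\{\xi\xi'<0\}$, and the curve $\{\phi=1\}$ is straight there. The closures of these sectors contain both rays of $\ker\xi$. This contradicts $x_{ij}\in\cG$.
\end{proof}

\section{Higher codimension and Euclidean sections}\label{sec:codim}

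Now let $V=X\oplus Z$ with $\dim Z=n-k$, and put $D=k(n-k)$. The graphs $H_\al$ of maps $\al\in\Lin(X,Z)$ form a chart of $\Gr_k(V)$. For a unit vector $z\in Z$ let $L_z=z\otimes X^*$. A coset $w+L_z$, $w\in L_z^\perp=\Lin(X,z^\perp)$, is a chart of the set of hyperplanes in $W_{z,w}=H_w\oplus\R z$.

The subspaces $L_z$ are very special, so the Marstrand--Mattila slicing theorem does not apply to them. However its proof (see \cite{Mat}) works in the range of dimensions that we need.

\begin{lemma}\label{l:slicing}
Let $\mu$ be an $s$-Frostman measure on $\Lin(X,Z)$, $D-1<s\le D$, and let $k-1<t<s-D+k$. Then for almost every $z$ we have $\mu=\int\mu_{z,w}\,dw$, where $\mu_{z,w}$ is a measure on $w+L_z$, and
\be\label{e:slicing}
 \iint I_t(\mu_{z,w})\,dw\,dz\le C\,I_{D-k+t}(\mu)<\infty
\ee
with $C$ independent of $\mu$.
\end{lemma}

\begin{proof}
Let $f$ be a mollification of $\mu$. The orthogonal projection of $\eta\in\Lin(X,Z)$ to $L_z$ has length $|\eta^*z|$. So by Plancherel's theorem
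$$
 \int I_t(f|_{w+L_z})\,dw=c\int|\hat f(\eta)|^2|\eta^*z|^{t-k}\,d\eta\le c\int|\hat\mu(\eta)|^2|\eta^*z|^{t-k}\,d\eta .
$$
We have $|\eta^*z|\ge c|\eta|\,|\langle z,e\rangle|$ for a unit vector $e$ depending on $\eta$. Since $0<k-t<1$, it follows that $\int|\eta^*z|^{t-k}dz\le C|\eta|^{t-k}$. Hence the integral of the right-hand side over $z$ is at most $CI_{D-k+t}(\mu)$.

Fix $z$ for which the right-hand side is finite. On a bounded set the energy dominates the square of the mass, so the projection of $\mu$ to $L_z^\perp$ has an $L^2$ density. This gives the disintegration. By Lebesgue's differentiation theorem, the slices of the mollifications converge weakly to $\mu_{z,w}$ for almost all $w$. Now \eqref{e:slicing} follows from the lower semicontinuity of energy and Fatou's lemma.
\end{proof}

A measure of finite $t$-energy is an increasing limit of its $t$-Frostman restrictions. So almost all $\mu_{z,w}$ vanish on sets of dimension at most $k-1$, and the statements about null sets in Lemma \ref{l:proj} apply to them.

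\begin{proof}[\bf Proof of Theorem \ref{t:main}$'$]
If the theorem fails, there is a nonzero measure $\mu$ as in Lemma \ref{l:slicing} supported on non-cylindrical planes isometric to $X$. Apply Proposition \ref{p:hyper} in each $W_{z,w}$. It shows that for almost all $z$ and $\mu$-almost all $\al$, the plane $H_\al$ is cylindrical in $H_\al\oplus\R z$. This is a Borel condition on $(\al,z)$. By Fubini's theorem it holds for some $\al\in\supp\mu$ and all vectors $z$ of some basis of~$Z$.

We obtain a basis $v_1,\dots,v_{n-k}$ of a complement to $H_\al$ such that $\Phi(y\pm v_i)=\Phi(y)$ for all unit $y\in H_\al$. By convexity $\Phi(y+v)\le\Phi(y)$ for all $v\in\conv\{\pm v_i\}$. Since $\Phi(y+v)+\Phi(y-v)\ge2\Phi(y)$, equality holds. Thus $H_\al$ is cylindrical, a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:euclid}]
First consider a subspace $W$ of dimension $k+1$. We claim that there is a quadratic form $Q_W$ that equals $\Phi^2$ on all Euclidean hyperplanes of $W$ outside at most three pencils (compare \cite[Section 4]{Iv} and \cite[Section 3]{IMN25}). If all of them lie in one pencil there is nothing to prove. Otherwise three of them are coordinate hyperplanes $H_1,H_2,H_3$. Every quadratic monomial survives on some $H_i$, and the forms $\Phi^2|_{H_i}$ agree on intersections. So they extend to a form $Q_W$. If a Euclidean hyperplane $H$ contains none of the $H_i\cap H_j$, then the form $(\Phi^2-Q_W)|_H$ vanishes on three distinct hyperplanes of $H$ and hence is zero.

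Let $\mathcal Q$ be the set of quadratic forms $Q$ on $V$ such that $\{\Phi^2=Q\}$ has positive measure. It is at most countable, because distinct forms agree only on a null set. Put $q(y)=\frac12d_y^2(\Phi^2)$. At almost every point of $\{\Phi^2=Q\}$ we have $q(y)=Q$, so $Q\ge0$. If $Q$ is degenerate, then some line parallel to its kernel and missing 0 meets this set in a set of positive length. Then the unit sphere contains a segment.

Suppose that the Euclidean planes not accounted for by $\mathcal Q$ have dimension greater than $D-1$, and take a nonzero measure $\mu$ on them as in Lemma \ref{l:slicing}. By Fubini's theorem, a null cone in $V$ meets almost every $W_{z,w}$ in a null set. By Lemma \ref{l:proj}(a) it then meets $\mu$-almost every $H_\al$ in a null set.

For almost every $W=W_{z,w}$, the form $q(y)$ is defined and restricts to $Q_W$ at almost all points of $\{y\in W:\Phi^2(y)=Q_W(y)\}$. This set contains $\mu_{z,w}$-almost all planes. Hence, for $\mu$-almost all $\al$ and almost all $z$, the restriction of $q(y)$ to $H_\al\oplus\R z$ is the same for almost all $y\in H_\al$. Using a countable dense set of $z$, we see that $q$ equals a single form $Q_\al$ almost everywhere on $H_\al$. By homogeneity $\Phi^2=Q_\al$ on $H_\al$. By Lemma \ref{l:proj}(b), $Q_\al=Q_\beta$ for $\mu_{z,w}\times\mu_{z,w}$-almost all pairs. Thus $Q_\al$ is essentially constant on almost every slice.

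Partition the space of forms into countably many Borel sets of diameter at most $\ep$, and let $A_i$ be their preimages under $\al\mapsto Q_\al$. Almost every slice is concentrated on one $A_i$. Applying \eqref{e:slicing} to each $\mu|_{A_i}$ and summing, we get
$$
 0<\iint I_t(\mu_{z,w})\,dw\,dz\le C\iint_{|Q_\al-Q_\beta|\le\ep}|\al-\beta|^{-(D-k+t)}\,d\mu(\al)\,d\mu(\beta).
$$
Let $\ep\to0$. By dominated convergence, $Q_\al=Q_\beta$ on a set of pairs of positive measure. So $Q_\al$ equals one form $Q$ on a set of positive measure. The cone $\{\Phi^2=Q\}$ contains the corresponding planes, hence it is not null. Thus $Q\in\mathcal Q$, contrary to the choice of~$\mu$.
\end{proof}

\end{document}
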